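# The quantum Boltzmann equation for a weakly interacting Fermi gas out of equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Boltzmann–Nordheim (Uehling–Uhlenbeck) equation from the Hamiltonian dynamics of an infinite Fermi gas in dimension $d\ge2$. The two-body interaction has strength $\lambda$. It is smooth, has an ultraviolet cutoff, and vanishes when two of its four momenta coincide. We prove that a homogeneous quasi-free state, not necessarily near equilibrium, remains asymptotically quasi-free up to time $\tau_0\lambda^{-2}$, and that its momentum distribution follows the kinetic equation. Nothing is assumed about the evolved state.

## 1. Introduction

### Previous results

It is a long-standing conjecture that the momentum distribution of a weakly interacting Fermi gas obeys the Boltzmann–Nordheim equation at times of order $\lambda^{-2}$. The following is known.

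- Hugenholtz [Hu] identified the relevant terms of the perturbation series, and Ho and Landau [HL] treated the second order. Further term-by-term analyses are in [BCEP, LS1]. These do not control the remainder.
- Erdős, Salmhofer and Yau [ESY] derived the equation assuming that the evolved state stays approximately quasi-free. X. Chen and Holmer [CH] derived the equation without quantum statistics, assuming regularity of the evolved state.
- T. Chen and Hott [ChH] and Cárdenas and T. Chen [CC] obtained unconditional results in regimes where collisions give a vanishing correction.
- Madsen, Nam, Spohn and Tran [MNST], building on [LS2], reached short kinetic times unconditionally. Their result concerns lattice fermions in $d\ge4$ *at thermal equilibrium*, and gives the damping of a time correlation function.

Out of equilibrium, control of the truncation error has remained open; see the recent account in [LP]. The classical analogues are theorems, both for hard spheres [La, DHM] and for nonlinear waves [DH].

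### The result

Let $\mathfrak A$ be the CAR algebra over $L^2(\mathbb R^d)$, with $\{a(k),a^*(k')\}=\delta(k-k')$. Let $\alpha^\lambda_t$ be the Heisenberg dynamics of $\int\frac12|k|^2a^*(k)a(k)\,dk+\lambda V$, where
$$V=\frac14\int\delta(k_1+k_2-k_3-k_4)\,v(k_1,k_2,k_3,k_4)\,a^*(k_1)a^*(k_2)a(k_3)a(k_4)\,dk .$$
The kernel $v$ is defined on the hyperplane $k_1+k_2=k_3+k_4$. It is antisymmetric in $(k_1,k_2)$ and in $(k_3,k_4)$, and exchanging the two pairs conjugates it. We assume
$$v=\big(|k_1-k_2|\,|k_3-k_4|\,|k_1-k_3|\,|k_1-k_4|\big)^4\,u,\qquad u\in C_c^\infty. \tag{A}$$

Put $q=k_1-k_3$ and $\tilde q=k_1-k_4$. The energy mismatch is
$$\Theta=\tfrac12\big(|k_1|^2+|k_2|^2-|k_3|^2-|k_4|^2\big)=q\cdot\tilde q .$$
With $W_i=W(k_i)$, the Boltzmann–Nordheim equation is
$$\partial_\tau W=\mathcal C(W),\qquad \mathcal C(W)(k_1)=\pi\int\delta(\Theta)\,|v|^2F_W\,dq\,d\tilde q, \tag{1.1}$$
$$F_W=(1-W_1)(1-W_2)W_3W_4-W_1W_2(1-W_3)(1-W_4).$$

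For $d\ge2$ the measure $\delta(q\cdot\tilde q)\,dq\,d\tilde q$ is locally finite. Hence $\mathcal C$ is a continuous polynomial map on $C_b(\mathbb R^d)$. So (1.1) has a unique local solution, analytic in $\tau$, and its gain–loss form preserves $0<W<1$.

Let $\omega_W$ be the gauge-invariant quasi-free state with $\omega_W(a^*(k)a(k'))=W(k)\delta(k-k')$.

**Theorem 1.** *Let $d\ge2$ and assume (A). Let $W_0\in C^\infty(\mathbb R^d)$ satisfy $0<W_0<1$, and let $W(\tau)$ solve (1.1) with $W(0)=W_0$. There is $\tau_0>0$ such that, for every $X\in\mathfrak A$,*
$$\lim_{\lambda\to0}\ \sup_{0\le\tau\le\tau_0}\Big|\omega_{W_0}\big(\alpha^\lambda_{\tau/\lambda^2}(X)\big)-\omega_{W(\tau)}(X)\Big|=0 .$$

To our knowledge this is the first unconditional derivation of the nonlinear quantum Boltzmann equation at the kinetic time from a deterministic many-body Hamiltonian.

**Scope.** As in Lanford's theorem, $\tau_0$ is small but independent of $\lambda$. Assumption (A) covers the kernel $\hat\Phi(q)-\hat\Phi(\tilde q)$ of a Schwartz pair potential multiplied by a smooth symmetric cutoff that removes large momenta and nearly coinciding momenta. On the collision manifold $|k_1-k_2|^2=|k_3-k_4|^2=|q|^2+|\tilde q|^2$, so only high energies and small momentum transfers are cut from the cross-section. Pair potentials without this cutoff are not covered.

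### Method

We start from two ideas of [MNST]. The first is to measure the Duhamel remainder in the Hilbert norm of the state. The second is that the "leading motives" inserted into one line of a diagram add up to the collision operator. In [MNST] these insertions cancel, because $\mathcal C$ vanishes at equilibrium. Here they generate the nonlinear flow (Section 6).

The remainder estimate of [MNST] needs a stationary state. We replace stationarity by a Gronwall argument, which loses only $e^{C\lambda t}$ because Fermi fields are bounded (Section 5). To beat this loss we must expand to order about $1/\lambda$, rather than $|\log\lambda|$.

We reach this order without counting diagrams. Each fermionic diagram is dominated, pointwise in its times, by the same diagram of an auxiliary classical Gaussian model whose amplitudes are all nonnegative (Section 3). Gaussian concentration then bounds their sum (Section 4).

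We use Wick's theorem, the Cotlar–Stein lemma, and the following two facts.

**(G)** Let $\xi,g$ be independent standard Gaussian vectors in $\mathbb R^N$, let $F$ be a polynomial map into a finite-dimensional seminormed space, and let $q\ge1$. The Maurey–Pisier inequality [Pi] states
$$\|F(\xi)-\mathbb EF(\xi)\|_{L^q}\le\tfrac\pi2\|DF(\xi)g\|_{L^q}.$$
Also $\mathbb E\|Jg\|^q\le\|J\|_{\rm op}^q\,\mathbb E\|g\|^q$ for every real $N\times N$ matrix $J$ and every seminorm on $\mathbb R^N$, by Jensen's inequality.

**(S)** Let $st$ be an edge of a connected loopless multigraph without cut vertices. The vertices can be ordered with $s$ first and $t$ last so that every other vertex has an earlier and a later neighbour [LEC].

## 2. The expansion

Write $\omega=\omega_{W_0}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Unless indicated otherwise, constants depend only on $d,v,W_0$.

Fix an open ball $B$ containing all four momenta on $\operatorname{supp}u$. Fix $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $B$. The field $\psi(x)=\int\chi(k)e^{ik\cdot x}a(k)\,dk$ is bounded.

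The interaction $V$ is the integral of the translates of a quartic polynomial in $\psi,\psi^*$ with Schwartz kernel. Restrict this integral to a large ball. For $|t|\le1$, each commutator in the Dyson series replaces one field by three, against a kernel bounded in $L^1$ uniformly in the ball. The series therefore converges for small $|t|$, uniformly in the ball. Removing the restriction and using the group law defines the translation-covariant dynamics $\alpha_t^\lambda$.

The field $\psi(x,t)=\alpha^\lambda_t(\psi(x))$ solves
$$\psi(t)=\psi_0(t)-i\lambda\int_0^tU_{t-s}\,N(\psi(s),\psi(s),\psi(s))\,ds. \tag{2.1}$$
Here $\psi_0$ is the free field, $U_r$ is the Fourier multiplier $\chi(k)e^{-ir|k|^2/2}$, and
$$N(A_1,A_2,A_3)(x)=\int K(y)\,A_1(x+y_1)^*A_2(x+y_2)A_3(x+y_3)\,dy$$
with $K$ a Schwartz function. The term of order $j\ge1$ is
$$\psi_j(t)=-i\lambda\sum_{j_1+j_2+j_3=j-1}\int_0^tU_{t-s}N(\psi_{j_1}(s),\psi_{j_2}(s),\psi_{j_3}(s))\,ds .$$

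For $\eta\in(0,1]$ put
$$T=\eta^2\lambda^{-2},\qquad n=\lfloor\eta/\lambda\rfloor .$$
All times lie in $[0,T]$, and $\lambda$ is always small depending on $\eta$.

Let $m=(W_0/(1-W_0))^{1/2}$. On polynomials in the fields, let $X\mapsto\hat X$ be the algebra homomorphism given by $a(k)\mapsto m(k)a(k)$ and $a^*(k)\mapsto m(k)^{-1}a^*(k)$. Write $X^\#$ for $X$ or $X^*$.

- A *field of order $j$ at $x$* is one of $X,\hat X,\hat X^*$, where $X=\psi_j^\#(x,s)$.
- A *bracket of order $j+j'$* is $\{\hat X,\hat Y^*\}$, where $X=\psi_j^\#(0,s)$ and $Y=\psi_{j'}^\#(0,s)$ have the same $\#$.

**Proposition 2.** *There is $C_0\ge1$, independent of $\eta$, with the following property. Let $X$ be a product, in any order, of $p_1$ fields at $x_1,\dots,x_{p_1}$ and $p_2$ brackets. Let $j$ be the total order and $p=p_1+2p_2$. If $j+p\le20n$, then*
$$|\omega(X)|\le C_0^{\,j+p}\,\eta^j\,(j+p)^{p_1/2}\prod_i\langle x_i\rangle^2 .$$

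Brackets cost no factorial. This will be essential in Section 5.

### Diagrams

Each $\psi_j$ is a sum over ternary trees with $j$ vertices and $2j+1$ leaves. The anticommutator of two odd monomials is a signed sum over one contraction between them, multiplied by the remaining factors in some order.

By Wick's theorem, $\omega(X)$ is thus a sum over *diagrams*. A diagram consists of $p$ rooted trees, one contracted pair of leaves joining the two trees of each bracket, and a pairing of all other leaves. Every pair joins an $a$ to an $a^*$.

Joining paired leaves gives a graph with $j$ four-valent vertices, $p$ one-valent roots, and $E=2j+p/2$ edges. Give the ends $k_1,k_2$ of a vertex the sign $+$, and the ends $k_3,k_4$ and the root of $\psi$ the sign $-$. Taking an adjoint reverses signs. Every edge then joins a $+$ end to a $-$ end.

Let $Z\subset\mathbb R^E$ be the space of scalar edge momenta that are conserved at each vertex. It is parametrized by the $\nu=j+p/2$ momenta $\kappa$ of the leaf pairs, as $k=M\kappa$. The entries of $M$ are $0,\pm1$, and $|k|\ge|\kappa|$. We equip $Z$ with the measure $d\kappa$.

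Up to a factor of modulus at most one, a diagram equals $\lambda^j\int\mathcal A\,dt$ over a subset of $[0,T]^j$. The amplitude $\mathcal A$ is an integral over $Z^d$ of the product of:

- a phase $\exp(\frac i2\sum_e\sigma_e|k_e|^2)$, where $\sigma_e\in[-T,T]$ is the time difference between the ends of $e$;
- $v$ or $\bar v$ at each vertex, and $\chi(k)e^{\pm ik\cdot x_i}$ at each root;
- on each leaf pair, a smooth function from a fixed finite list, which we may take to be compactly supported.

Let $\mathcal L$ be the list of the $4j$ linear forms $k_1-k_2$, $k_3-k_4$, $k_1-k_3$, $k_1-k_4$ at the vertices. Use (A), extract a factor $e^{-|k_e|^2/4}$ from each end, and apply Fourier inversion to the remaining $C_c^\infty$ factors. This gives
$$\mathcal A=\int A(b)\,\mu(db),\qquad\int\prod_e\langle b_e\rangle^2\,|\mu|(db)\le C^E\prod_i\langle x_i\rangle^2, \tag{2.2}$$
where
$$A(b)=\int_{Z^d}\prod_{\ell\in\mathcal L}|\ell(k)|^4\,\prod_e e^{-(1-i\sigma_e)|k_e|^2/2+ib_e\cdot k_e}\,d\kappa .$$

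## 3. A positive majorant

Fix a diagram and its times. For scalar momenta put $Q=\prod_{\ell\in\mathcal L}\ell$ and
$$\Lambda(F)=\int_ZF(k)\prod_ee^{-(1-i\sigma_e)k_e^2/2}\,d\kappa,\qquad I=\int_{\mathbb R^E}\big|\Lambda(Qe^{i\beta\cdot k})\big|^2\prod_e\frac{d\beta_e}{\pi\langle\beta_e\rangle^2}.$$

**Lemma 3.** *For $d\ge2$ we have $|A(b)|\le C^E\,I\prod_e\langle b_e\rangle^2$.*

*Proof.* Let $S$ be the compression of $\operatorname{diag}(\sigma_e)$ to $Z$. Let $\mathcal G=(1-iS)^{-1}$ on $Z_{\mathbb C}$, extended by zero on $Z^\perp$. It is normal and symmetric, with $\|\mathcal G\|\le1$. For real $\beta$ we have $\operatorname{Re}\beta\cdot\mathcal G\beta=|\mathcal G\beta|^2$.

For polynomials $F$, Gaussian integration gives
$$\Lambda(Fe^{i\beta\cdot k})=\Lambda(1)\,e^{-\beta\cdot\mathcal G\beta/2}\,\mathbb E\,F(\mathcal G^{1/2}g+i\mathcal G\beta),\qquad|\Lambda(1)|\le C^E, \tag{3.1}$$
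where $g$ is standard Gaussian on $Z$. Since $\sum_\ell|\ell(u)|^2\le12|u|^2$, the arithmetic–geometric mean inequality gives, for each $\varepsilon>0$,
$$|Q(u)|^2\le C_\varepsilon^E\,e^{\varepsilon|u|^2}\qquad(u\in\mathbb C^E). \tag{3.2}$$

Let $b^1,\dots,b^d\in\mathbb R^E$ be the Cartesian components of $b$. Put $R^2=\sum_i|\mathcal Gb^i|^2$, $\varpi=\prod_e\langle b_e\rangle^2$ and $\varepsilon=1/(12d)$.

*Step 1.* We show that for $u\in\mathbb C^E$ and $|\zeta_i|\le1$,
$$|\Lambda(1)|^2\,\Big|Q\Big(\mathcal Gu+\mathcal G\sum_i\zeta_ib^i\Big)\Big|^2\le C^E\varpi I\,e^{R^2/4+\varepsilon|u|^2}. \tag{3.3}$$

The polynomial $H(\beta)=\mathbb E\,Q(\mathcal G^{1/2}g+i\mathcal G\beta)$ equals $Q(\mathcal G\beta)$ plus terms of degree less than $4j$. Take $\beta=y+\sum_iz_ib^i$, where $y\in\mathbb R^E$ has density proportional to $e^{-3|y|^2}$, and the $z_i$ are independent and uniform on $[-c,c]$ with $c^2=1/(8d)$. Then
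$$|\mathcal G\beta|^2\le2|y|^2+R^2/4,\qquad e^{-y_e^2}\le2\langle b_e\rangle^2\langle\beta_e\rangle^{-2}.$$
So (3.1) yields
$$|\Lambda(1)|^2\,\mathbb E|H(\beta)|^2\le C^E\varpi I\,e^{R^2/4}.$$

Write $Q(\mathcal G\beta)=\sum_{|\alpha|+|\gamma|=4j}c_{\alpha\gamma}y^\alpha z^\gamma$. The $c_{\alpha\gamma}$ are also the top-degree coefficients of $H$ in the orthogonal basis of products of monic Hermite and Legendre polynomials. These have squared norms at least $\alpha!\,6^{-|\alpha|}(c/2)^{2|\gamma|}$. Hence
$$\sum|c_{\alpha\gamma}|^2\alpha!\le C^E\,\mathbb E|H(\beta)|^2.$$
Now (3.3) follows from Cauchy–Schwarz and the bound $\sum_{\alpha,\gamma}|u^\alpha|^2/\alpha!\le C^Ee^{\varepsilon|u|^2}$.

*Step 2.* For $y\in Z_{\mathbb C}$, apply the three-lines theorem on $0\le\operatorname{Re}z\le1$ to
$$z\mapsto Q\Big(\mathcal G^{1/2}|\mathcal G|^{z-1/2}y+\mathcal G\sum_i\zeta_ib^i\Big).$$
On $\operatorname{Re}z=0$ use (3.2). On $\operatorname{Re}z=1$ the first vector is $\mathcal Gu$ with $|u|=|y|$, so (3.3) applies. At $z=1/2$ we obtain
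$$|\Lambda(1)|^2\,\Big|Q\Big(\mathcal G^{1/2}y+\mathcal G\sum_i\zeta_ib^i\Big)\Big|^4\le C^E\varpi I\,e^{3\varepsilon|y|^2+(1/4+2d\varepsilon)R^2}. \tag{3.4}$$

*Step 3.* Put $X_l=\mathcal G^{1/2}g_l+i\mathcal Gb^l$ for $l\le d$, with independent $g_l$. Using (3.1) in each coordinate,
$$|A(b)|\le C^E|\Lambda(1)|^d\,e^{-R^2/2}\;\mathbb E\prod_{\ell}\max_l|\ell(X_l)|^4 .$$
By Jensen's formula, the mean of $\log|\sum_l\zeta_lc_l|$ over the torus $|\zeta_l|=1$ is at least $\log\max_l|c_l|$. Summing over $\ell$ gives
$$\prod_\ell\max_l|\ell(X_l)|\le\max_{|\zeta_l|=1}\Big|Q\Big(\sum_l\zeta_lX_l\Big)\Big| .$$

Apply (3.4) with $y=\sum_l\zeta_lg_l$. We have $3\varepsilon|y|^2\le\frac14\sum_l|g_l|^2$, so the Gaussian expectation costs at most $C^E$. Also $1/4+2d\varepsilon<1/2$ and $|\Lambda(1)|^{d-2}\le C^E$. This proves the lemma. ∎

## 4. Summing the majorants

### 4.1 The auxiliary model

Expand the square in $I$ and integrate over $\beta$. Each edge then carries a momentum $k=(k',k'')\in\mathbb R^2$, and each end carries the weight
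$$h(k)=e^{-|k|^2/4-|k'-k''|/2}.$$
Thus $I$ is a Feynman amplitude for the dispersion relation $(k'^2-k''^2)/2$.

Let $P=(k_1-k_2)(k_3-k_4)(k_1-k_3)(k_1-k_4)$. Then $\lambda^j\int_{[0,T]^j}I\,dt$ is the value of the same graph with the vertex kernel
$$w(k_1,\dots,k_4)=\lambda P(k')P(k'')\prod_{i=1}^4h(k_i)\int_0^Te^{is(q'\tilde q'-q''\tilde q'')}\,ds$$
and the root function $f_s(k)=h(k)e^{-is(k'^2-k''^2)/2}$. Both are conjugated wherever the original factor is.

A *flattening* of $w$ is the operator with kernel $w\,\delta(k_1+k_2-k_3-k_4)$ from $L^2$ of some of the four variables to $L^2$ of the others. It has type $1|3$ or $2|2$, according to how the variables are split.

**Lemma 4.** *The $1|3$ flattenings of $w$ have norm at most $C\eta$. The $2|2$ flattenings have norm at most $C\lambda$. This remains true if one factor $h(k_i)$ is multiplied by $e^{|k_i|^2/8}$.*

*Proof.* By symmetry, three cases suffice.

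*Case $k_1\,|\,k_2k_3k_4$.* The squared norm is $\sup_{k_1}\int|w|^2\,dq\,d\tilde q$. The factor in front of the time integral is at most $C\lambda|q'|e^{-c|q|^2-c|\tilde q|^2}$. By Plancherel's theorem, the squared modulus of the time integral has $\tilde q'$-integral $2\pi T/|q'|$. This gives $C\lambda^2T=C\eta^2$.

For the other two cases we use another consequence of Plancherel's theorem. Suppose the images of $|\alpha|^2dy$ and $|\tilde\alpha|^2dy$ under a real function $\phi$ have densities at most $D$. Then the kernel
$$\alpha(y)\,\tilde\alpha(\tilde y)\int_0^Te^{is(\phi(y)-\phi(\tilde y))}\,ds \tag{4.1}$$
has operator norm at most $2\pi D$.

*Case $k_1k_2\,|\,k_3k_4$.* The operator is a direct integral over the total momentum $2k$. Write $k_{1,2}=k\pm y$ and $k_{3,4}=k\pm\tilde y$. Each fibre is $\lambda$ times a fixed finite sum of kernels (4.1), with
$$\phi=y'^2-y''^2,\qquad|\alpha(y)|,|\tilde\alpha(y)|\le C|y'y''|e^{-c|y|^2}.$$
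Integrating first in $y'$ shows that $D\le C$.

*Case $k_1k_3\,|\,k_2k_4$.* Fix $q=k_1-k_3=k_4-k_2$, and put $y=k_1$, $\tilde y=k_4$. Each fibre is $\lambda|q|$ times a fixed finite sum of kernels (4.1). Now $|\alpha(y)|,|\tilde\alpha(y)|\le Ce^{-c|y|^2}$, and $\phi$ is affine with gradient of length $|q|$. So $D\le C/|q|$. ∎

We now pass to finite dimensions. Put $L=\lambda^{-10}$. Let $\Lambda_L$ be the Riemann sum for $\Lambda$ over $\kappa\in L^{-1}\mathbb Z^\nu$, restricted to $\max_e|k_e|\le L$. Define $I_L$ from $\Lambda_L$ as $I$ is defined from $\Lambda$.

**Lemma 5.** *If $E\le40/\lambda$, then $I\le2I_L+e^{-\lambda^{-2}}$.*

*Proof.* Put $F(\beta)=\Lambda(Qe^{i\beta\cdot k})$ and define $F_L$ likewise. It suffices to show $|F|\le|F_L|+e^{-\lambda^{-2}}$. Both functions depend only on the projection of $\beta$ onto $Z$, so let $\beta\in Z$.

By (3.1), (3.2) and $\|S\|\le\lambda^{-2}$,
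$$|F(\beta)|\le C^Ee^{-|\mathcal G\beta|^2/4}\le C^Ee^{-\lambda^4|\beta|^2/8}.$$
This settles the case $|\beta|\ge\lambda^{-4}$.

Otherwise, Poisson summation writes the unrestricted Riemann sum as $\sum_\gamma F(\beta+\gamma)$. Here $\gamma\in Z$ runs over the solutions of $M^{\mathsf T}\gamma\in2\pi L\mathbb Z^\nu$. These points are separated by at least $2\pi L/\sqrt E\ge\lambda^{-9}$. So the terms with $\gamma\ne0$ contribute at most
$$C^E\sum_{l\ge1}(2l+3)^Ee^{-\lambda^{-14}l^2/32}.$$
By (3.2), the restriction $\max_e|k_e|\le L$ changes the sum by at most $C^Ee^{-L^2/8}$. Both errors are far smaller than $e^{-\lambda^{-2}}$. ∎

The discrete model has index set $\mathbb K=(L^{-1}\mathbb Z\cap[-L,L])^2$. Its root vectors are $L^{-1}f_s$, which are bounded in $\ell^2$. Its vertex tensor is
$$w_L=L^{-2}\,w\,\mathbf 1_{k_1+k_2=k_3+k_4}.$$

The kernel $w/\lambda$ is Lipschitz, and it and its gradient are bounded by $CT^2e^{-c|k|^2}$. Discretization therefore changes each $2|2$ fibre by $O(\lambda T^2/L)$ in Hilbert–Schmidt norm, and each squared $1|3$ norm by $O(\lambda^2T^4/L)$. Restricting to $\mathbb K$ does not increase norms. Hence the bounds of Lemma 4 hold for $w_L$.

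### 4.2 A Gaussian matrix estimate

The next lemma is in the spirit of the random tensor estimates of [DNY]. We need it with no logarithmic loss on the leading term.

**Lemma 6.** *Let $t_{abcd}$ be a real tensor on $\mathbb R^N$. Suppose its $1|3$ flattenings have norm at most $\delta$ and its $2|2$ flattenings have norm at most $\epsilon$. Let $\mathsf M_{ad}=\sum_{b,c}t_{abcd}\,g_bg'_c$, with $g,g'$ independent standard Gaussian vectors. For even $q\ge\max(2,\log N)$,*
$$\big(\mathbb E\|\mathsf M\|_{\rm op}^q\big)^{1/q}\le C(\delta+\epsilon q).$$

*Proof.* Realize $g_b=A_b+A_b^*$ and $g_c'=B_c+B_c^*$ on a bosonic Fock space. Then $\mathbb E\operatorname{tr}(\mathsf M^{\mathsf T}\mathsf M)^{q/2}$ is a sum of $N$ vacuum expectations. It therefore suffices to bound $\mathsf M$ by $C(\delta+\epsilon q)$ on vectors with at most $q$ particles of each type.

On such vectors the column operators $(A_b)_b$ and $(B_c)_c$ have norm at most $\sqrt q$. The terms $A^*B$ and $B^*A$ factor through a $2|2$ flattening, so they have norm at most $C\epsilon q$. The term $AB$ is the adjoint of a term of the form
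$$X=\sum t_{abcd}\,|a\rangle\langle d|\,A_b^*B_c^*.$$
It remains to bound $X$. We put $X^*X$ in normal order.

The term with two contractions has norm at most $\delta^2$.

The term with no contraction has kernel $\sum_at_{abcd}t_{ab'c'd'}$, acting from $(b,c,d')$ to $(b',c',d)$. This is the composition of $(b,c)\to(a,d)$ with $(a,d')\to(b',c')$. So it contributes at most $q^2\epsilon^2$.

The two terms with one contraction are alike. One of them is $\sum_i\mathsf B_i$, summed over the $B$-particles. Here $\mathsf B_i$ acts on the matrix index and on particle $i$ by the symmetric kernel
$$\langle d,c'|\mathsf B|d',c\rangle=\sum_{a,b}t_{abcd}\,t_{abc'd'}.$$
Composing $d'\to(a,b,c')$ with $(a,b,c)\to d$ gives $\|\mathsf B\|\le\delta^2$. Each $1|3$ flattening of $\mathsf B$ has norm at most $\delta\epsilon$; for example, compose $c\to(a,b,d)$ with $(a,b)\to(c',d')$.

For $i\ne l$, the product $\mathsf B_i\mathsf B_l$ consists of two copies of $\mathsf B$ sharing one index $e$. It is the composition of $c_i\to(d,c_i',e)$ with $(e,d',c_l)\to c_l'$. Hence $\|\mathsf B_i\mathsf B_l\|\le\delta^2\epsilon^2$. The Cotlar–Stein lemma now gives $\|\sum_i\mathsf B_i\|\le\delta^2+q\delta\epsilon$.

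Altogether $\|X\|^2\le3(\delta+\epsilon q)^2$. ∎

### 4.3 Proof of Proposition 2

Regard $\mathbb C^{\mathbb K}$ as $\mathbb R^N$, so that $\log N=O(|\log\lambda|)$. Let $\xi,g,g'$ be independent standard complex Gaussian vectors. Define the real-trilinear map
$$\mathcal T(u_2,u_3,u_4)(k_1)=\sum_{k_2,k_3,k_4}w_L\;\overline{u_2(k_2)}\,u_3(k_3)\,u_4(k_4).$$
Set
$$\phi_0=\xi,\qquad\phi_i=\sum_{a+b+c=i-1}\mathcal T(\phi_a,\phi_b,\phi_c),\qquad J_i=D_\xi\phi_i .$$
Let $q_0=2j+p\le40n$. For $2i+1\le q_0$ put $x_i=\big\|\|J_i\|_{\rm op}\big\|_{L^{q_0/(2i+1)}}$. We claim that
$$x_i\le(C\eta)^i. \tag{4.2}$$

Let $\mathsf M(u,u')$ be the real matrix obtained by filling two of the three slots of $\mathcal T$. Passing to real coordinates changes flattening norms by a bounded factor. Lemmas 4 and 6 therefore give
$$\|\mathsf M(g,g')\|_{L^{q_0}}\le C(\eta+\lambda q_0+\lambda\log N)\le C\eta. \tag{4.3}$$

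The law of $\xi$ is invariant under $\xi(k)\mapsto e^{i\theta+ik\cdot x}\xi(k)$, and each $\phi_i$ is equivariant. Hence $\mathbb E\phi_a=0$ and $\mathbb E\phi_a(k)\phi_b(l)=0$, while $\mathbb E\overline{\phi_a(k)}\phi_b(l)=0$ unless $k=l$. Since $w$ vanishes when $k_2=k_3$ or $k_2=k_4$, we get $\mathbb E\,\mathsf M(\phi_a,\phi_b)=0$.

Let $q_a=q_0/(2a+1)$, $q_b=q_0/(2b+1)$ and $1/q=1/q_a+1/q_b$. By (G),
$$\|\mathsf M(\phi_a,\phi_b)\|_{L^q}\le\tfrac\pi2\big(\|\mathsf M(J_ag,\phi_b)\|_{L^q}+\|\mathsf M(\phi_a,J_bg)\|_{L^q}\big).$$
Introduce the seminorm $|u|_*=(\mathbb E_g\|\mathsf M(g,u)\|_{\rm op}^q)^{1/q}$. Condition on $\xi$, use the second part of (G), and apply Hölder's inequality. This gives
$$\|\mathsf M(J_ag,\phi_b)\|_{L^q}\le x_a\,\big\||\phi_b|_*\big\|_{L^{q_b}}.$$
Using both parts of (G) again, and then (4.3),
$$\big\||\phi_b|_*\big\|_{L^{q_b}}\le\tfrac\pi2\,x_b\,\big\||g'|_*\big\|_{L^{q_b}}\le C\eta\,x_b .$$
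The other term is symmetric. So $\|\mathsf M(\phi_a,\phi_b)\|_{L^q}\le C\eta\,x_ax_b$.

By the chain rule, $J_i$ is a sum of terms $\mathsf M(\phi_a,\phi_b)J_c$. Hölder's inequality gives
$$x_0=1,\qquad x_i\le C\eta\sum_{a+b+c=i-1}x_ax_bx_c .$$
There are at most $7^i$ ternary trees with $i$ vertices, so (4.2) follows.

Now associate a random variable $X^{\rm cl}$ with $X$. Write $f\cdot u=L^{-1}\sum_kf_s(k)u(k)$, where $s$ is the time of the root in question.

- Replace each field of order $i$ by $f\cdot\phi_i$.
- Replace each bracket of orders $i,i'$ by $\mathbb E_g\big[(f\cdot J_ig)\overline{(f\cdot J_{i'}g)}\big]$.

Adjoints are replaced by complex conjugates.

The classical Wick expansion of $\mathbb EX^{\rm cl}$ runs over exactly the same diagrams as that of $\omega(X)$, and it has no signs. Each diagram carries the normalization $L^{-2j-p}=L^{-2\nu}$. Therefore
$$\mathbb EX^{\rm cl}=\sum_{\rm diagrams}\lambda^j\int_{[0,T]^j}I_L\,dt .$$

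By (G), $\|f\cdot\phi_i\|_{L^{q_0/(2i+1)}}\le C\sqrt{q_0}\,x_i$, and a classical bracket is at most $C\|J_i\|_{\rm op}\|J_{i'}\|_{\rm op}$. The numbers $2i+1$ attached to the $p$ roots add up to $q_0$. So Hölder's inequality and (4.2) give
$$\mathbb EX^{\rm cl}\le C^p\,q_0^{p_1/2}\,(C\eta)^j .$$

Combine this with (2.2) and Lemmas 3 and 5. The number of diagrams, multiplied by $(\lambda T)^j$, is at most $e^{C|\log\lambda|/\lambda}$. So the errors from Lemma 5 add up to less than $\eta^j$. ∎

## 5. The remainder

From now on $C_0\eta\le1/4$. We work in the GNS representation of $\omega$, with vector $\Omega$.

Since $0<W_0<1$, the vector $\Omega$ is cyclic and separating for $\mathfrak A''$, and the modular group sends $a^*(k)$ to $m(k)^{2it}a^*(k)$ [AW, BR]. Let $J$ now denote the modular conjugation, and put $X^\circ=JX^*J$. The map $X\mapsto X^\circ$ is an isometric $*$-antihomomorphism of $\mathfrak A''$ into its commutant, and $\|X^\circ\Omega\|=\|X^*\Omega\|$. For polynomials in the fields,
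$$X\Omega=\hat X^\circ\,\Omega. \tag{5.1}$$
For generators this is Tomita's relation. It extends to products because $\hat X^\circ$ lies in the commutant.

Put $\Gamma=\sum_{j\le n}\psi_j$. We have no useful bound on its operator norm. The next lemma shows that on $\Omega$ it nevertheless acts like a bounded element of the commutant.

**Lemma 7.** *For each $x$, $s$ and $\#$ there is $\Xi\in\mathfrak A'$ with $\|\Xi\|\le C$ such that, for all $A\in\mathfrak A$,*
$$\big\|A\big(\Gamma^\#(x,s)-\Xi\big)\Omega\big\|^2\le C\,2^{-n}\,\|A^*A\Omega\| .$$

*Proof.* By translation invariance take $x=0$. Let $G=\widehat{\Gamma^\#(0,s)}$ and $Y=\{G,G^*\}$. Then $Y\ge GG^*$, and $Y$ is a sum of brackets.

Let $\xi_i$ be the part of $Y^i\Omega$ of total order at most $n$. There are at most $2^{j+2i}$ products of $i$ brackets with total order $j$. For $i\le n+1$ and $j\le3n$, Proposition 2 bounds the norm of each such product on $\Omega$ by $C_0^{2i}4^{-j}$. With $C_1=8C_0^2$ this gives
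$$\|\xi_i\|\le C_1^i\quad(i\le n+1),\qquad\|Y\xi_i-\xi_{i+1}\|\le C_1^{i+1}2^{-n}\quad(i\le n).$$

Let $\Pi$ be the spectral projection of $Y$ on $(2C_1,\infty)$, and put $u_i=C_1^{-i}\|\Pi\xi_i\|$. Since $2C_1\|\Pi\xi_i\|\le\|\Pi Y\xi_i\|$, we have
$$u_i\le\tfrac12(u_{i+1}+2^{-n}),\qquad u_{n+1}\le1.$$
Hence $u_1\le2^{1-n}$, and so $\|\Pi Y\Omega\|\le3C_12^{-n}$.

Take $\Xi=((1-\Pi)G)^\circ$. Then $\|\Xi\|^2\le2C_1$. By (5.1), the quantity to be estimated is
$$\|(\Pi G)^\circ A\Omega\|^2\le\langle A\Omega,(\Pi Y)^\circ A\Omega\rangle\le\|A^*A\Omega\|\,\|\Pi Y\Omega\| .\qquad∎$$

**Proposition 8.** *If $\eta$ is small enough, then for $0\le t\le T$,*
$$\rho(t):=\max_\#\big\|(\psi^\#-\Gamma^\#)(0,t)\,\Omega\big\|\le C\,2^{-n/4}.$$

*Proof.* The truncated field satisfies (2.1) with $N(\Gamma,\Gamma,\Gamma)-\mathcal E$ as the nonlinearity. Here $\mathcal E$ is the sum of $N(\psi_{j_1},\psi_{j_2},\psi_{j_3})$ over $j_i\le n$ with $j_1+j_2+j_3\ge n$. Proposition 2 gives $\|\mathcal E^\#\Omega\|\le C2^{-n}$.

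Translations are implemented by unitaries that fix $\Omega$. For a translation-covariant field $F$, the vector $(U_rF)^\#(0)\Omega$ is obtained from $F^\#(0)\Omega$ by applying a function of their generator of modulus at most one. Therefore
$$\rho(t)\le\lambda\int_0^t\Big(\max_\#\big\|\big(N(\psi,\psi,\psi)-N(\Gamma,\Gamma,\Gamma)\big)^\#(0,s)\,\Omega\big\|+C2^{-n}\Big)ds .$$

Let $\psi^{(1)},\psi^{(2)},\psi^{(3)}$ be three exact fields, or their adjoints, at time $s$ and at positions $y_1,y_2,y_3$. Let $\Gamma^{(i)}$ and $\Xi_i$ be the corresponding operators.

By Lemma 7 with $A=1$, we have $\|(\psi^{(i)}-\Xi_i)\Omega\|\le\rho(s)+C2^{-n/2}$. The $\psi^{(i)}$ and $\Xi_l$ are bounded, and each $\Xi_l$ commutes with each $\psi^{(i)}$. Replacing the rightmost field three times gives
$$\big\|\psi^{(1)}\psi^{(2)}\psi^{(3)}\Omega-\Xi_3\Xi_2\Xi_1\Omega\big\|\le C\big(\rho(s)+2^{-n/2}\big).$$
In the same way, Lemma 7 with $A=\Gamma^{(1)}\Gamma^{(2)}$, $\Gamma^{(1)}$ and $1$, together with Proposition 2, gives
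$$\big\|\Gamma^{(1)}\Gamma^{(2)}\Gamma^{(3)}\Omega-\Xi_3\Xi_2\Xi_1\Omega\big\|\le C\langle y\rangle^C2^{-n/2}.$$

Integrating against the Schwartz kernel $K$, we obtain
$$\rho(t)\le C\lambda\int_0^t\big(\rho(s)+2^{-n/2}\big)\,ds,$$
with $C$ independent of $\eta$. Gronwall's inequality gives $\rho\le2^{-n/2}e^{C\eta^2/\lambda}$. Since $n=\lfloor\eta/\lambda\rfloor$, the claim follows for small $\eta$. ∎

## 6. The limit of each order

Let $X$ be a monomial in operators $a^\#(f)$ with $f\in C_c^\infty(B)$. Each of these is the integral of $\psi^\#(x)$ against a Schwartz function. Let $\delta_s=i[\alpha_s^0(V),\cdot\,]$.

Split the time integrals of the tree expansion according to the order of the times. The term of total order $j$ in $\alpha_t^\lambda(X)$ is then
$$X_j(t)=\lambda^j\int_{t\ge t_1\ge\dots\ge t_j\ge0}\delta_{t_j}\cdots\delta_{t_1}\,\alpha_t^0(X)\,dt_1\cdots dt_j .$$
In this section $j$ and $X$ are fixed, and constants may depend on them.

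**Proposition 9.** *As $\lambda\to0$, uniformly in $\tau\in[0,\eta^2]$, the quantity $\omega(X_j(\tau/\lambda^2))$ tends to $0$ for odd $j$. For $j=2l$ it tends to*
$$\frac{\tau^l}{l!}\,\partial_\sigma^l\,\omega_{W(\sigma)}(X)\Big|_{\sigma=0}.$$

To *insert a melon* into an edge is to cut the edge and attach its two halves to two new vertices, which are joined to each other by three edges. A diagram is *melonic* if it arises by repeated insertions from edges that join the roots in pairs. These correspond to the leading graphs of [LS2, MNST].

**Lemma 10.** *Every non-melonic diagram contributes $O(\lambda)$.*

*Proof.* By (2.2) and Lemma 3, it suffices to bound the value of the graph in the continuum model of Section 4.1. This value factorizes over connected components.

If two momenta at some vertex are forced to coincide, the value is zero. By the balance of signs, this happens when the vertex carries a loop, or when removing it cuts off a part without roots.

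Suppose that the roots are divided into inputs and outputs. Suppose also that the vertices are ordered so that each has at least one incoming and one outgoing edge. Then the graph is a composition of flattenings, as in [MS]. By Lemma 4 its norm is $O(1)$. The norm is $O(\lambda)$ if some vertex has type $2|2$.

*Components with $p\ge4$ roots.* The number $p$ is even. Merge $i\in\{1,2\}$ of the roots into a vertex $s$, merge the others into a vertex $t$, and add the edge $st$. Unless the value is zero, (S) provides an ordering as above.

If no vertex has type $2|2$, each vertex changes the number of open lines by $\pm2$. Then $p/2-i$ has the parity of the number of vertices. This fails for one of the two choices of $i$, so the value is $O(\lambda)$.

*Components with two roots.* Join the two root edges into one edge, with the bounded weight $h^2$. This gives a closed four-regular graph $G$. We allow arbitrary bounded weights on its edges.

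If $G$ has a loop or a cut vertex, its integrand vanishes. Otherwise cut any edge $st$, and treat its halves as an input at $s$ and an output at $t$. By (S), the cut graph is a bounded multiplication operator. The value of $G$ is the integral of this multiplier. By the last sentence of Lemma 4, we may keep a factor $e^{-|k|^2/8}$ for that integral. So the value is $O(1)$, and it is $O(\lambda)$ if the ordering has a $2|2$ vertex.

A two-edge cut splits $G$ into two closed graphs $G_1,G_2$, by joining the cut edges on each side. Let $\mathcal M$ be the smallest class that contains the graph with two vertices and four parallel edges, and that contains $G$ whenever it contains $G_1$ and $G_2$. By induction, a graph in $\mathcal M$ opened at any edge is melonic.

We show by induction that every $G\notin\mathcal M$ has value $O(\lambda)$. There are three cases.

1. *$G$ has a two-edge cut.* Say $G_1\notin\mathcal M$. Integrating out the other side gives a bounded weight on one edge of $G_1$. The induction hypothesis applies.

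2. *$G$ has no two-edge cut, but has a double edge $uv$.* There is no triple edge. Merging $u$ and $v$ and deleting the double edge gives a loopless four-regular graph without two-edge cuts, hence without cut vertices. Apply (S), with the merged vertex as $s$ and an edge at $u$ as $st$. Then place $u$ first and $v$ second. The vertex $v$ has type $2|2$.

3. *$G$ has no two-edge cut and is simple.* Take any ordering from (S). Let $v$ be the first vertex with at least two incoming edges. If it has exactly two, we are done. Otherwise they come from three distinct vertices, each with one incoming edge. Move $v$ to just before the latest of them, $u$. Only the edge $uv$ changes direction, and both $u$ and $v$ now have type $2|2$. ∎

*Proof of Proposition 9.* By Lemma 10 we need only consider melonic diagrams, so $j=2l$. The phases of the roots cancel in pairs.

The vertices form $l$ pairs, one for each insertion. These pairs are intrinsic: two vertices are paired exactly when they lie in one component and no two-edge cut of its closed graph separates them.

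The two vertices of a pair carry the same four momenta with opposite signs. So the amplitude depends on the times only through the differences $r_1,\dots,r_l$ within the pairs. Each insertion adds two free momenta $q_i,\tilde q_i$ and a phase $e^{\pm ir_iq_i\cdot\tilde q_i}$. The rest of the integrand is in $C_c^\infty$. Integrating first over the $\tilde q_i$ gives
$$|\mathcal A(r)|\le C\prod_i\langle r_i\rangle^{-d},$$
which is integrable since $d\ge2$.

Fix a total order of the times, and fix $r$ compatible with it. Consider $\lambda^{2l}$ times the volume of the remaining $l$ time variables. It is at most $\tau^l$. It converges, uniformly in $\tau$, to $\tau^l/l!$ if the pairs are $(t_1,t_2),\dots,(t_{2l-1},t_{2l})$, and to zero otherwise.

Let $\Phi_l(r;W)$ be the sum of the time-ordered melonic diagrams with these consecutive pairs, computed by Wick's rule with any smooth $W$ in place of $W_0$. Dominated convergence gives
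$$\omega\big(X_{2l}(\tau/\lambda^2)\big)\to\frac{\tau^l}{l!}\,\Psi_l(W_0),\qquad\Psi_l(W)=\int_{\mathbb R_+^l}\Phi_l(r;W)\,dr .$$

Consider the earliest pair $(t_{2l-1},t_{2l})$. None of the three lines created by its insertion contains another vertex. Otherwise the latest vertex on such a line would have no parent in its tree, since a parent is a root or a later vertex. So the earliest pair is a bare melon, inserted into a leaf pair of a diagram counted in $\Phi_{l-1}$. Conversely, every such insertion gives a diagram counted in $\Phi_l$.

The derivations replace single fields by odd monomials, so the fermionic sign of the outer pairing is unchanged. Summing over the insertions into one leaf pair $xy$ therefore replaces $\omega_W(xy)$ by $\omega_W(\delta_{s'}\delta_s(xy))$, where $s-s'=r_l$. Indeed, all other terms of this expectation contain a loop and vanish.

This is the sum of leading motives of [MNST, §7]. It equals
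$$\omega_W\big(\delta_{s'}\delta_s(a^*(k)a(k'))\big)=\delta(k-k')\,c_{s-s'}(W)(k),\qquad c_r(W)(k_1)=\int|v|^2\cos(r\Theta)\,F_W\,dq\,d\tilde q .$$
To check this, test against $\int\varphi\,a^*a$. Commuting it with $V$ multiplies $v$ by $\varphi_1+\varphi_2-\varphi_3-\varphi_4$. Wick's rule for the second commutator then gives
$$\int\varphi\,c_r(W)\,dk=\frac14\int|v|^2e^{ir\Theta}(\varphi_1+\varphi_2-\varphi_3-\varphi_4)F_W\,dk_1\,dq\,d\tilde q,$$
and symmetrization yields the formula. For $a(k)a^*(k')$ the sign is opposite, by the anticommutation relations.

Consequently
$$\Phi_l(r_1,\dots,r_l;W)=\frac d{d\varepsilon}\,\Phi_{l-1}\big(r_1,\dots,r_{l-1};W+\varepsilon c_{r_l}(W)\big)\Big|_{\varepsilon=0}.$$
As above, $c_r(W)$ and all its $k$-derivatives are $O(\langle r\rangle^{-d})$. Moreover $\int_0^\infty c_r(W)\,dr=\mathcal C(W)$. Hence
$$\Psi_l(W)=\frac d{d\varepsilon}\,\Psi_{l-1}\big(W+\varepsilon\,\mathcal C(W)\big)\Big|_{\varepsilon=0},\qquad\Psi_0(W)=\omega_W(X).$$
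By the chain rule, $\partial_\sigma^l\omega_{W(\sigma)}(X)|_{\sigma=0}$ satisfies the same recursion as a function of the initial datum. ∎

## 7. Proof of Theorem 1

Fix $\eta$ as in Proposition 8. Choose $\tau_0\le\eta^2$ smaller than the radius of convergence of the Taylor series of $W(\tau)$.

Modes outside $B$ evolve freely. The states factorize over $L^2(B)\oplus L^2(B^c)$, and $W(\tau)=W_0$ outside $B$. By density, it suffices to treat a monomial $X$ as in Section 6.

Write $\alpha_t^\lambda(X)=A_1\cdots A_p$, where the $A_i$ are the evolved factors. Let $G_i$ be the expansion of $A_i$ through a fixed order $\bar\jmath$, and let $R_i=A_i-G_i$. Propositions 2 and 8 give
$$\limsup_{\lambda\to0}\ \sup_{t\le T}\|R_i\Omega\|\le C_X2^{-\bar\jmath}.$$

We use the identity
$$A_1\cdots A_p-G_1\cdots G_p=\sum_iA_1\cdots A_{i-1}R_iH_i,\qquad H_i=G_{i+1}\cdots G_p .$$
Put $D=\hat H_i\hat H_i^*$. By (5.1) and Cauchy–Schwarz,
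$$\|R_iH_i\Omega\|^2=\langle R_i\Omega,R_iD^\circ\Omega\rangle\le\|R_i\Omega\|\Big(\|A_i\|\,\|D\Omega\|+\|G_i^*G_i\Omega\|^{1/2}\|D^2\Omega\|^{1/2}\Big).$$
By Proposition 2, the expression in parentheses is bounded as $\lambda\to0$ by a constant independent of $\bar\jmath$. By the same proposition, the terms of $\omega(G_1\cdots G_p)$ of total order greater than $\bar\jmath$ add up to at most $C_X2^{-\bar\jmath}$.

Since the $A_i$ are bounded,
$$\limsup_{\lambda\to0}\ \sup_{t\le T}\Big|\omega(\alpha_t^\lambda(X))-\sum_{j\le\bar\jmath}\omega(X_j(t))\Big|\le C_X\,2^{-\bar\jmath/2}.$$
By Proposition 9, the finite sum at $t=\tau/\lambda^2$ converges uniformly to a partial sum of the Taylor series of $\omega_{W(\tau)}(X)$. Letting $\bar\jmath\to\infty$ proves the theorem. ∎

## References

[AW] H. Araki, W. Wyss, Representations of canonical anticommutation relations, *Helv. Phys. Acta* 37 (1964).

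[BCEP] D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, On the weak-coupling limit for bosons and fermions, *Math. Models Methods Appl. Sci.* 15 (2005); From the N-body Schrödinger equation to the quantum Boltzmann equation: a term-by-term convergence result in the weak coupling regime, *Commun. Math. Phys.* 277 (2008).

[BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer, §§5.2–5.3.

[CC] E. Cárdenas, T. Chen, Quantum Boltzmann dynamics and bosonized particle-hole interactions in fermion gases, arXiv:2306.03300.

[CH] X. Chen, J. Holmer, The derivation of the Boltzmann equation from quantum many-body dynamics, arXiv:2312.08239.

[ChH] T. Chen, M. Hott, On the emergence of quantum Boltzmann fluctuation dynamics near a Bose–Einstein condensate, arXiv:2106.03825.

[DH] Y. Deng, Z. Hani, Full derivation of the wave kinetic equation, *Invent. Math.* 233 (2023); Long time justification of wave turbulence theory, arXiv:2311.10082.

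[DHM] Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

[DNY] Y. Deng, A. Nahmod, H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, *Invent. Math.* 228 (2022).

[ESY] L. Erdős, M. Salmhofer, H.-T. Yau, On the quantum Boltzmann equation, *J. Stat. Phys.* 116 (2004).

[HL] T. G. Ho, L. J. Landau, Fermi gas on a lattice in the van Hove limit, *J. Stat. Phys.* 87 (1997).

[Hu] N. M. Hugenholtz, Derivation of the Boltzmann equation for a Fermi gas, *J. Stat. Phys.* 32 (1983).

[La] O. E. Lanford, Time evolution of large classical systems, *Lecture Notes in Physics* 38 (1975).

[LEC] A. Lempel, S. Even, I. Cederbaum, An algorithm for planarity testing of graphs, in *Theory of Graphs (Rome, 1966)*, Gordon and Breach, 1967.

[LP] J. Lukkarinen, S. Pirnes, Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators, arXiv:2610.31374.

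[LS1] J. Lukkarinen, H. Spohn, Not to normal order: notes on the kinetic limit for weakly interacting quantum fluids, *J. Stat. Phys.* 134 (2009).

[LS2] J. Lukkarinen, H. Spohn, Weakly nonlinear Schrödinger equation with random initial data, *Invent. Math.* 183 (2011).

[MNST] P. S. Madsen, P. T. Nam, H. Spohn, M.-B. Tran, On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas, arXiv:2605.13499.

[MS] J. Mingo, R. Speicher, Sharp bounds for sums associated to graphs of matrices, *J. Funct. Anal.* 262 (2012).

[Pi] G. Pisier, Probabilistic methods in the geometry of Banach spaces, *Lecture Notes in Mathematics* 1206 (1986), Theorem 2.2.
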